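\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Ebb}{\mathbb{E}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\newword}[1]{\textsl{#1}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Lip}{Lip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Invariant measures for generic pairs]{Invariant measures for generic pairs\\ of conservative diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

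\begin{abstract}
A smooth volume-preserving diffeomorphism may have periodic orbits and invariant tori that no small perturbation removes. Koropecki and Nassiri asked whether a generic pair of area-preserving surface diffeomorphisms is nevertheless ergodic, and whether it is minimal. We answer both questions affirmatively, in every dimension $d\ge2$ and every class $C^k$, $1\le k\le\infty$, by classifying the invariant measures. Let $f$ be any volume-preserving bi-Lipschitz homeomorphism of a closed connected manifold, with finitely many fixed points. We prove that, for a $C^k$-generic volume-preserving (or symplectic) diffeomorphism $g$, the volume is the only probability measure invariant under both $f$ and $g$. For a generic pair it is even the only stationary measure, so that the random orbit of every point equidistributes. No hyperbolicity is assumed or used.
\end{abstract}

\keywords{Unique ergodicity, stationary measure, conservative diffeomorphisms, genericity}

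\thanks{\emph{2020 Math.~Subj.~Class.}: 37C20; 37C40; 37C85}

\maketitle

\section{Preliminaries}

Let $M$ be a closed connected manifold of dimension $d\ge2$, and let $\lambda$ be a smooth positive probability measure on it. We fix a Riemannian metric whose volume is $\lambda$. A \newword{conservative map} is a bi-Lipschitz homeomorphism of $M$ that preserves $\lambda$. Given $1\le k\le\infty$, we let $\Dcal$ be one of the following Polish groups, with the $C^k$ topology:
\begin{itemize}
\item the group of all $C^k$ diffeomorphisms that preserve $\lambda$;
\item if $M$ is symplectic and $\lambda$ is its normalized Liouville measure, any closed group of $C^k$ symplectomorphisms that contains the smooth Hamiltonian diffeomorphisms.
\end{itemize}
A property is \newword{generic} if it holds on a dense $G_\delta$ set. A pair $(g_1,g_2)$ of conservative maps is \newword{uniquely stationary} if $\lambda$ is the only Borel probability measure $\mu$ with $\mu=\frac12(g_{1*}\mu+g_{2*}\mu)$.

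\begin{proposition}\label{gdelta}
The uniquely stationary pairs form a $G_\delta$ set in the uniform topology. If $(g_1,g_2)$ is such a pair and $i_1,i_2,\ldots$ are independent and uniform in $\{1,2\}$, then for every $x\in M$ the sequence $g_{i_n}\cdots g_{i_1}(x)$ is almost surely equidistributed with respect to $\lambda$.
\end{proposition}

\begin{proof}
Let $A\psi=\frac12(\psi\circ g_1+\psi\circ g_2)$. All weak limits of the measures $N^{-1}\sum_{n<N}A^{*n}\delta_{x_N}$ are stationary. Hence the pair is uniquely stationary iff
$$
\inf_N\Bigl\lVert\frac1N\sum_{n<N}A^n\psi-\int\psi\,d\lambda\Bigr\rVert_\infty=0
$$
for all $\psi$ in a countable dense subset of $C(M)$. This is a $G_\delta$ condition. The second statement is Breiman's law of large numbers~\cite{breiman}.
\end{proof}

We shall need random walks whose probabilities depend on the position. A \newword{walk} is a triple $W=(g,f,p)$, where $g,f$ are conservative maps and $p=(p_{-1},p_0,p_1)$ consists of nonnegative Lipschitz functions such that
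$$
\sum_ep_e=\sum_ep_e\circ f^{-e}=1.
$$
Its \newword{trajectory} from $x_0=x$ is defined by
$$
z_l=g(x_l),\qquad x_{l+1}=f^{e_l}(z_l),
$$
where $e_l$ takes the value $e$ with probability $p_e(z_l)$. We write $P_x$ for the law of this Markov chain. The \newword{word} $w=(e_0,\ldots,e_{n-1})$ has \newword{weight} $\pi(w)=\prod_{l<n}p_{e_l}(z_l)$. A probability measure is \newword{stationary} for $W$ if it is invariant for the chain $(x_l)$; thus $\lambda$ is always stationary.

The \newword{reverse} of $W$ is the walk $W^*=(g^{-1},f,p^*)$, where $p^*_e=p_{-e}\circ f^e$. We record two facts.
\begin{itemize}
\item[(W1)] If $z_l$ has law $\lambda$ and $n>l$, then $x_n$ has law $\lambda$. Conditionally on $x_n$ and $e_{n-1}$, the sequence $z_{n-1},z_{n-2},\ldots,z_l$ is a trajectory of $W^*$.
\item[(W2)] Let $\Lambda\ge2$ bound the Lipschitz constants of $g$, $f^{\pm1}$ and the $p_e$. Suppose that $\dist(x,x')\le\gamma$ and that $g'$ is uniformly $\gamma$-close to $g$. Then the trajectories of $(g,f,p)$ from $x$ and of $(g',f,p)$ from $x'$ can be coupled so that, with probability at least $1-\Lambda^{5n}\gamma$, they stay within $\Lambda^{5n}\gamma$ of each other up to time $n$.
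\end{itemize}
For (W1), note that for each word the map $z_l\mapsto x_n$ preserves $\lambda$, and that $p_{e_i}(z_i)=p^*_{-e_i}(x_{i+1})$. For (W2), let the two trajectories use the same exponents for as long as possible. While they do, their distance at time $l$ is at most $\Lambda^{3l}\gamma$, and the next exponents differ with probability at most $3\Lambda^{3l+2}\gamma$.

We now describe our perturbations. Fix a finite atlas in whose charts $\lambda$ is a multiple of the Lebesgue measure; in the symplectic case use Darboux charts. Consider concentric balls of radii $b,2b,3b$ in a chart. A coordinate vector field is the Hamiltonian field of a linear function vanishing at the center (with respect to two of the coordinates, in the volume case). Multiply this function by a rescaled cutoff, equal to $1$ up to radius $5b/2$ and supported in the largest ball. We obtain divergence-free, respectively Hamiltonian, fields $V_1,\ldots,V_d$ whose $C^\ell$ norms are $O(b^{-\ell})$. For $t\in\Rbb^d$ with $\abs t\le b/2$, let $T_t\in\Dcal$ be the time-one map of $\sum t_jV_j$. On the ball of radius $2b$ we have $T_t(x)=x+t$. We call the family $T$ a \newword{local translation}; the balls of radii $b$ and $3b$ are its \newword{core} and its \newword{support}.

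Let $m$ be a large integer and $r>0$ a small number, and set
$$
a=r^m,\qquad K=a^{-d-2}.
$$
Cover $M$ by the cores of local translations $T^i$ of radius comparable to $r^3$. We require that the supports have diameter at most $r^3/4$ and split into a bounded number of families of pairwise disjoint sets. Let the $t_i\in\Rbb^d$ be independent, each distributed as $a$ times a fixed random vector whose density is smooth and supported in the unit ball. The \newword{noise of scale $(m,r)$} is the composition $h$ of the maps $T^i_{t_i}$, taken one family after the other. Both $h$ and $h^{-1}$ have the following properties, with constants independent of $m$ and $r$.
\begin{itemize}
\item[(N1)] The map is within $C_\ell r^{m-3\ell}$ of the identity in the $C^\ell$ sense, whenever $3\ell<m$. In particular it moves points by at most $Ca$.
\item[(N2)] Its value at $z$ depends only on the $t_i$ with $i\in I(z)$, where $I(z)$ indexes the supports lying within $r^3/4$ of $z$. If $\dist(z,z')>r^3$, then $I(z)\cap I(z')=\emptyset$.
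\item[(N3)] Its value at $z$ has a density with respect to $\lambda$, whose supremum and Lipschitz constant are at most $Ca^{-d-1}$.
\end{itemize}
Only (N3) needs a comment. If $z$ lies in the core of $T^i$, then $h(z)=\alpha(\beta(z)+t_i)$, where $\alpha,\beta$ are conservative, $C^1$-close to the identity, and independent of $t_i$. So the bounds hold conditionally on the other variables, and they survive averaging.

Starting from $(m_0,r_0)$, put
$$
m_{j+1}=m_j^4,\qquad r_{j+1}=a_j^{m_j},
$$
where $a_j,K_j$ correspond to $(m_j,r_j)$. Let the $h_j$ be independent noises of scales $(m_j,r_j)$. By (N1) the infinite composition
$$
H=\cdots\circ h_2\circ h_1\circ h_0
$$
converges in $C^\infty$ to an element of $\Dcal$, which we call the \newword{cascade} issued from $(m_0,r_0)$. If $m_0$ is large and $r_0$ is small, then all values of $H$ and of its partial compositions lie in any prescribed $C^\infty$ neighborhood of the identity. We always assume that they are $2$-bi-Lipschitz. Since $\prod_{i<j}m_i\le m_j^{1/3}$, we have $\log(1/a_j)\le m_j^{5/3}\log(1/r_0)$, and therefore
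\begin{equation}\label{growth}
K_j\le\exp(m_j^2)\qquad\text{for all large $j$.}
\end{equation}

\section{The main result}

A pair $(g_1,g_2)$ of conservative maps may have the following properties:
\begin{itemize}
\item[(A)] it is \newword{ergodic}: every Borel set invariant under both maps has $\lambda$-measure $0$ or~$1$;
\item[(B)] it is \newword{minimal}: every orbit of the semigroup generated by $g_1,g_2$ is dense;
\item[(C)] it is \newword{uniquely ergodic}: $\lambda$ is the only probability measure invariant under both maps;
\item[(D)] it is uniquely stationary.
\end{itemize}
Clearly (D) implies (C), and (C) implies (A). Moreover (D) implies (B), because the closure of a semigroup orbit carries a stationary measure.

None of these properties is $C^\infty$-generic for a single map, on account of periodic points and of KAM tori. Koropecki and Nassiri~\cite{kn} proved that a $C^k$-generic pair of area-preserving surface diffeomorphisms is topologically transitive, and asked whether it satisfies (A) and (B) \cite[Question~2]{kn}. Dolgopyat and Krikorian~\cite{dk} proved ergodicity near topologically generating rotations of even-dimensional spheres, and conjectured that stable ergodicity is dense for tuples of conservative diffeomorphisms; see also~\cite{zhang}. For $k=1$ in the volume case, (A) follows from the recent preprint~\cite{c1} on generic ergodicity of a single map.

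We shall keep one of the two maps fixed. Some restriction on it is then unavoidable.

\begin{example}
Suppose that $f$ is the identity on a ball. The elements $g\in\Dcal$ having a nondegenerate fixed point inside that ball form a nonempty open set. For each of them, $f$ and $g$ preserve a common Dirac measure.
\end{example}

A condition on the fixed points of $f$ turns out to be enough.

\begin{theorem}\label{main}
Let $f$ be any conservative map with finitely many fixed points. Then for a generic $g\in\Dcal$ the pair $(g,f\circ g)$ is uniquely stationary. In particular, the pair $(f,g)$ is uniquely ergodic and minimal.
\end{theorem}

The map $f$ may be piecewise linear, or integrable, or of finite order; a half-turn of the $2$-sphere will do.

\begin{corollary}\label{pairs}
A generic pair in $\Dcal\times\Dcal$ satisfies \textup{(A), (B), (C), (D)}, and the random orbit of every point is almost surely equidistributed.
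\end{corollary}

Let us compare this with what is known about measure rigidity. Stationary measures of random diffeomorphisms have been classified by Brown and Rodriguez Hertz on surfaces~\cite{brh}, and in higher dimension by Brown, Eskin, Filip and Rodriguez Hertz~\cite{befrh1},~\cite{befrh2} and by B\'enard and Zhang~\cite{bz}. These theorems assume that the derivative is hyperbolic or expands on average. The density of expansion on average among pairs is stated as a conjecture by DeWitt and Dolgopyat~\cite{dd}; the genericity results of that paper allow an unbounded number of generators, or concern three or more generators near the isometries of special manifolds. The statement closest to ours is due to Tong~\cite{tong}, who proves (B) and (C) for generic pairs of Lebesgue-preserving expanding maps of the circle, by entropy growth. That argument needs one expanding generator.

Theorem~\ref{main} gives a residual set, not an open one. We therefore make no claim about stable ergodicity or expansion on average.

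\section{The case of an escaping walk}

Most of the work consists in excluding singular stationary measures. We first do this for walks that satisfy a weak condition at one scale.

\begin{definition}
A walk \newword{escapes at scale $(m,r)$} if, for all $x,y\in M$,
\begin{gather}
P_x\bigl(\dist(x_m,y)\le r\bigr)\le m^{-200},\tag{E1}\\
P_x\bigl(\dist(x_l,x_{2m})\le r\text{ for some $l$ with }0<\abs{l-2m}<m\bigr)\le\frac14-\frac1m.\tag{E2}
\end{gather}
It escapes \newword{with margin} if this remains true when $r$ is replaced by $2r$ and the right-hand sides by $m^{-200}/2$ and $1/4-2/m$.
\end{definition}

By the Markov property, (E1) also holds at all times after $m$.

Fix a walk $W=(g,f,p)$, and let $\Lambda\ge2$ be at least twice the Lipschitz constants of $g^{\pm1}$, $f^{\pm1}$, $p_e$ and $p_e^*$. In this section $C$ denotes constants that depend only on $\Lambda$ and on the data fixed on $M$. A scale $(m,r)$ is \newword{admissible} if $m$ and $1/r$ are large enough in terms of the same quantities. No relation between $m$ and $r$ is required.

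\begin{theorem}\label{ac}
Suppose that $W$ and $W^*$ escape with margin at an admissible scale $(m_0,r_0)$, and let $H$ be the cascade issued from it. Then, with probability at least $1-r_0$, all stationary measures of $(H\circ g,f,p)$ are absolutely continuous, and their densities form a bounded subset of $L^2(\lambda)$.
\end{theorem}

The perturbation $H$ is drawn only once. However, if a trajectory visits a place exactly once, the noise there acts on it as a fresh random kick. Exposing randomness along paths in this way goes back to Broder and Shamir~\cite{bs} for random graphs; perturbations along nonrecurrent orbit segments are used by Kaloshin and Hunt~\cite{kh}. Deducing absolute continuity from an $L^2$ estimate averaged over parameters is the transversality method, as in~\cite{ps} and~\cite{tsujii}.

Given points $x_0,\ldots,x_{n-1}$ and a finite set $V$, call the time $l<n$ \newword{$\sigma$-isolated} if $x_l$ is at distance greater than $\sigma$ from $V$ and from all $x_{l'}$ with $l'\ne l$, $l'<n$. We write $\tau(N)=\exp(-N/m^3)$.

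\begin{lemma}\label{isolated}
Suppose that a walk escapes at an admissible scale $(m,r)$. Let $m^4\le N\le n\le m^{40}$ and $\#V\le m^{81}$. Then, for every $x$, the $P_x$-probability that no time $l<N$ is $r$-isolated is at most $\tau(N)$.
\end{lemma}

\begin{proof}
Mark the times $3mi+2m$, for $0\le i<L=\lfloor N/(3m)\rfloor$. Say that a marked time $l$ is spoiled if $\dist(x_l,x_{l'})\le r$ for some $l'$ with $0<\abs{l'-l}<m$. Whether the $i$th mark is spoiled is known at time $3m(i+1)$. By (E2), it has probability at most $1/4$ given the past up to time $3mi$. By the Azuma--Hoeffding inequality, more than $L/2$ marks are unspoiled, except with probability $\exp(-L/8)$.

Call $l\in[m,n)$ a return if $x_l$ is within $r$ of $V\cup\{x_0,\ldots,x_{l-m}\}$. By (E1), this has probability at most $2m^{-119}$ given the past up to time $l-m$. Let $B=\lfloor Nm^{-5/2}\rfloor$. The probability that there are $B$ returns at mutual distances at least $m$ in time is at most $(2nm^{-119})^B\le\exp(-B)$. Otherwise there are fewer than $Bm$ returns.

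An unspoiled mark $l$ is $r$-isolated unless it is a return, or $x_l$ is within $r$ of $x_{l'}$ for a later return $l'$. The marks that are not returns give points at mutual distances greater than $r$, so at most $C$ of them lie within $r$ of any given point. Outside the two exceptional events we thus lose at most $(C+1)Bm<L/2$ unspoiled marks, and an isolated one remains. Finally, $\exp(-L/8)+\exp(-B)\le\tau(N)$.
\end{proof}

In the next three lemmas, $h$ is the noise of an admissible scale $(m,r)$, or its inverse, and
$$
G=u\circ h\circ v.
$$
Here $u,v$ are fixed conservative maps, and $u$, $v$ and all values of $G$ are $\Lambda$-bi-Lipschitz. We consider the walk $W_G=(G,f,p)$. The symbols $\Pbb,\Ebb$ refer to the noise variables $t=(t_i)$, while $P_x$ refers to the choice of the word for a given $t$. By (N3), $G(x)$ has a density $\kappa(x,\cdot)$ whose supremum and Lipschitz constant are at most $K$.

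To \newword{splice} a trajectory at $(l,z)$ means to replace $z_l=G(x_l)$ by $z$, and to continue from there with the same word and the same map $G$. Weights are functions of the word and of the points, since $z_i=f^{-e_i}(x_{i+1})$; after splicing they are computed at the new points.

\begin{lemma}\label{splice}
Fix finitely many starting points and words of length $n$. Let $\xi=(x_0,\ldots,x_n)$ be the first of the resulting trajectories of $W_G$, let $\xi'$ be the list of the others, and let $V$ be the set of points that the latter occupy at times $<n$. Let $F(\xi,\xi')$ be a bounded Borel function that vanishes unless the time $l$ is $r^2$-isolated. Then
$$
\Ebb\,F(\xi,\xi')=\Ebb\int F(\xi^{z},\xi')\,\kappa(x_l,z)\,d\lambda(z),
$$
where $\xi^z$ is $\xi$ spliced at $(l,z)$.
\end{lemma}

\begin{proof}
For a set $I$ of indices, let $F_I(t,z)$ be $F(\xi^z,\xi')$ if $I(v(x_l))=I$, and $0$ otherwise. Suppose that $F_I(t,z)\ne0$. In computing $\xi^z$ and $\xi'$, we evaluate $G$ only at points farther than $r^2$ from $x_l$. Hence we evaluate $h$ only at points farther than $r^2/\Lambda\ge r^3$ from $v(x_l)$. By (N2), no variable indexed by $I$ is involved. By induction along the trajectories, changing those variables changes neither $\xi^z$ nor $\xi'$.

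It follows that $F_I$ does not depend on $(t_i)_{i\in I}$, and that neither does $x_l$ whenever $F_I(t,\cdot)$ is not identically zero. In that case, given the variables outside $I$, the point $G(x_l)$ has density $\kappa(x_l,\cdot)$, again by (N2). Thus
$$
\Ebb\,F_I(t,G(x_l))=\Ebb\int F_I(t,z)\,\kappa(x_l,z)\,d\lambda(z),
$$
and we sum over $I$.
\end{proof}

Our first estimate has a poor constant, but it holds for all starting points at once.

\begin{lemma}\label{spread}
Assume that $W_G$ escapes at scale $(m,r)$ for every $t$. Let $m^4\le n\le m^{40}$ and $a^n\le\delta\le1$. Then, with probability at least $1-a$,
$$
P_x\bigl(\dist(x_n,y)\le\delta\bigr)\le K^3\delta^d+\tau(n)\qquad\text{for all $x,y\in M$.}
$$
\end{lemma}

\begin{proof}
Fix $x$ and a Borel set $E$, and put $Y=P_x(x_n\in E)$ and $q=(d+1)n$. Given $t$, run $q$ independent trajectories from $x$. Call one of them successful if it ends in $E$ and has an $r$-isolated time, $V$ being the set of points occupied by the preceding trajectories at times $<n$. Let $Z_i$ be the probability, given $t$, that the first $i$ are all successful. Since $qn\le m^{81}$, Lemma~\ref{isolated} gives
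$$
Z_q\ge\bigl(Y-\tau(n)\bigr)_+^q.
$$

To bound $\Ebb Z_i$, write $Z_i$ as a sum over $i$-tuples of words, and take a union bound over the isolated time $l$ of the $i$th trajectory. Apply Lemma~\ref{splice} to each term. Then bound $\kappa$ by $K$ and drop the requirement that $l$ be isolated. Summing over $e_l,\ldots,e_{n-1}$ and integrating in $z$ gives $\lambda(E)$, by (W1). The weights of the words $(e_0,\ldots,e_{l-1})$ add up to $1$. Therefore $\Ebb Z_i\le nK\lambda(E)\,\Ebb Z_{i-1}$, and Markov's inequality yields
\begin{equation}\label{tail}
\Pbb\bigl(Y>\tau(n)+nK^2\lambda(E)\bigr)\le K^{-q}.
\end{equation}

Let $x$ range over a $\gamma$-net, where $\gamma=\delta^d\Lambda^{-5n}\ge a^{(d+1)n}$, and let $E$ range over the closed balls of radius $3\delta$ centered on a $\delta$-net. There are at most $CK^{dn}$ such pairs. Hence, except with probability $CK^{-n}\le a$, none of the events in~\eqref{tail} occurs. By (W2) we then have, for arbitrary $x$ and $y$,
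$$
P_x\bigl(\dist(x_n,y)\le\delta\bigr)\le\tau(n)+CnK^2\delta^d+\delta^d\le\tau(n)+K^3\delta^d.\qedhere
$$
\end{proof}

The second estimate concerns one starting point, but it is small enough to absorb the constant in the first. Let $S_\delta$ be the heat operator of $M$ at time $\delta^2$. Its kernel is symmetric, nonnegative and of integral $1$, with supremum and Lipschitz constant at most $C\delta^{-d-1}$. Also, $\norm{S_\delta\psi-\psi}_\infty\le C\delta\Lip(\psi)$. Put
$$
\delta(m)=\exp(-m^7),\qquad R_m=S_{\delta(m^4)}-S_{\delta(m)}.
$$

\begin{lemma}\label{band}
Assume that $W_G$ and $W_G^*$ escape at scale $(m,r)$ for every $t$, and that $K\le\exp(m^2)$. Let $n=m^{32}$, and let $\nu_x$ be the law of $x_n$ under $P_x$. Then, for every $x$,
$$
\Ebb\,\norm{R_m\nu_x}_2^2\le\exp(-m^3/2).
$$
\end{lemma}

\begin{proof}
The kernel $J$ of $R_m^2$ has supremum and Lipschitz constant at most $\exp(Cm^{28})$, and satisfies
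\begin{equation}\label{kernel}
\int\abs{J(y,y')}\,d\lambda(y)\le4,\qquad
\Bigl\lvert\int J(y,y')\psi(y)\,d\lambda(y)\Bigr\rvert\le C\delta(m)\Lip(\psi).
\end{equation}
We have
\begin{equation}\label{square}
\norm{R_m\nu_x}_2^2=\sum_{w,w'}\pi(w)\pi(w')J(x_n,x'_n),
\end{equation}
where $(x_i)$ and $(x'_i)$ are the trajectories from $x$ along $w$ and $w'$. Isolation will refer to the first trajectory and to $V=\{x'_0,\ldots,x'_{n-1}\}$.

Let $N=m^6$, and call the times in $[n-N,n)$ late. For late $l$, let $\sigma_l$ be the distance from $x_l$ to $V\cup\{x_i:i<n,\ i\ne l\}$, and set
$$
\chi_l=\min\bigl(1,(\sigma_l/r^2-1)_+\bigr),\qquad
\omega_l=\chi_l\prod_{n-N\le i<l}(1-\chi_i),\qquad
\omega=\prod_{n-N\le i<n}(1-\chi_i).
$$
Then $1=\sum_l\omega_l+\omega$, and we insert this identity in~\eqref{square}.

\smallskip
\emph{The terms with $\omega_l$.} Since $\omega_l$ vanishes unless $l$ is $r^2$-isolated, Lemma~\ref{splice} applies. Fix $t,w,w'$. The endpoint $y$ of the trajectory spliced at $(l,z)$ is the image of $z$ under a conservative map. Take $y$ as the variable of integration. The point $z$ and all later points are $\Lambda^{2N}$-Lipschitz functions of $y$, while the earlier points and $V$ do not depend on $y$. Apart from the factor $\pi(w')\prod_{i<l}p_{e_i}(z_i)$, the integral is $\int J(y,x'_n)\psi(y)\,d\lambda(y)$, with
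$$
\psi(y)=\kappa(x_l,z)\,\omega_l\prod_{i\ge l}p_{e_i}(z_i).
$$
Since $r^{-1}\le K\le\exp(m^2)$,
$$
\Lip(\psi)\le K(1+2Nr^{-2}+N\Lambda)\Lambda^{2N}\le\exp(Cm^6).
$$
There are at most $3^N$ choices of $(e_l,\ldots,e_{n-1})$, and the factors we set aside add up to $1$. By~\eqref{kernel}, the total contribution of these terms to the expectation is at most $CN3^N\exp(Cm^6-m^7)\le\exp(-m^6)$ in absolute value.

\smallskip
\emph{The term with $\omega$.} We replace $J$ by $\abs J$, and $\omega$ by the indicator of the event
\begin{equation}\tag{$*$}
\text{no late time is $2r^2$-isolated.}
\end{equation}
By Lemma~\ref{isolated}, the pairs $w,w'$ with no $r$-isolated time at all contribute at most
$$
\exp(Cm^{28})\,\tau(n)=\exp(Cm^{28}-m^{29}).
$$
Every other pair satisfying $(*)$ has an $r$-isolated time $l<n-N$. Fix $l$, apply Lemma~\ref{splice}, bound $\kappa$ by $K$, and drop the isolation of $l$. We keep the condition $(*)$, which now refers to the spliced trajectory.

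Fix also $t$, $w'$ and $e_0,\ldots,e_{l-1}$. The point $z_l=z$ now has law $\lambda$. By (W1), so does $y=x_n$, and given $y$ and $e_{n-1}$ the points $z_{n-1},\ldots,z_{l+1}$ form a trajectory of $W_G^*$. Apply Lemma~\ref{isolated} to this trajectory and to the fixed set $G(V\cup\{x_0,\ldots,x_l\})$. Except with conditional probability $\tau(N)$, there is a late $i$ such that $z_i$ is farther than $r$ from that set and from the other points of this trajectory. Applying $G^{-1}$, we see that $i$ is $(r/\Lambda)$-isolated for the spliced trajectory. As $r/\Lambda>2r^2$, this contradicts $(*)$. Integrating in $y$ by means of~\eqref{kernel}, and summing over $l$ and the remaining exponents, we get a contribution of at most
$$
4nK\tau(N)\le4m^{32}\exp(m^2-m^3).
$$
The three bounds add up to less than $\exp(-m^3/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ac}]
Put $g_0=g$ and $g_{j+1}=h_j\circ g_j$. Let $\Omega_j$ be the event that, for all $i\le j$, the walk $(g_i,f,p)$ and its reverse escape with margin at scale $(m_i,r_i)$. It depends only on $h_0,\ldots,h_{j-1}$, and $\Omega_0$ holds by hypothesis. We drop the index $j$ from $m,r,a,K$.

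Assume $\Omega_j$, and let $G$ be either $g_{j+1}$ or $H\circ g$. Whatever the values of $h_j,h_{j+1},\ldots$, the maps $G^{\pm1}$ are uniformly $Ca$-close to $g_j^{\pm1}$. Over $3m$ steps the error in (W2) is $C\Lambda^{15m}r^m$, which is smaller than both $r/2$ and $m^{-200}/2$. Hence
\begin{equation}\label{robust}
\text{on $\Omega_j$, the walks $W_G$ and $W_G^*$ always escape at scale $(m,r)$.}
\end{equation}
We may therefore fix all noises but $h_j$, and apply the preceding lemmas to $G$. We may equally apply them to the reverse walk, since $G^{-1}=v^{-1}\circ h_j^{-1}\circ u^{-1}$.

We first show that escape passes to the next scale. Take $G=g_{j+1}$, and use Lemma~\ref{spread} with $n=m^4$ and $\delta=2r_{j+1}=2a^m$. The resulting bound is at most $a+\exp(-m)\le m^{-800}/2$, which is (E1) with margin at scale $(m_{j+1},r_{j+1})$. As for (E2), the times $l$ with $\abs{l-2m^4}<m$ are covered by (E2) at scale $(m,r)$ and the Markov property. Each of the other times is covered by (E1) at scale $(m,r)$. The total is at most
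$$
\frac14-\frac1m+2m^4m^{-200}\le\frac14-\frac2{m^4}.
$$
The same holds for the reverse walk, so $\Pbb(\Omega_j\setminus\Omega_{j+1})\le2a_j$. Thus $\Omega=\bigcap\Omega_j$ has probability at least $1-2\sum a_j\ge1-r_0$.

Now take $G=H\circ g$, and let $j$ be so large that~\eqref{growth} holds. Let $\Phi(x)=\norm{R_m\nu_x}_2^2$ be as in Lemma~\ref{band}, and let $\eta=\exp(-m^{33})$. Use that lemma together with Markov's inequality, and Lemma~\ref{spread} with $n=m^{37}$ and $\delta=\eta$. Outside a subset of $\Omega_j$ of probability at most $\exp(-m^3/4)+a$, we obtain
\begin{equation}\label{two}
\int\Phi\,d\lambda\le\exp(-m^3/4),\qquad\mu\bigl(B(y,\eta)\bigr)\le2K^3\eta^d,
\end{equation}
for all $y$ and all stationary measures $\mu$ of $W_G$. By the Borel--Cantelli Lemma, almost surely on $\Omega$ there is $j_0$ such that~\eqref{two} holds for all $j\ge j_0$.

By (W2) and~\eqref{square}, $\Lip(\Phi)\le\exp(Cm^{32})$. So $\Phi(x)$ exceeds its average over $B(x,\eta)$ by at most $\eta\exp(Cm^{32})$. A stationary $\mu$ equals $\int\nu_x\,d\mu(x)$. Convexity, Fubini's Theorem and~\eqref{two} now give
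$$
\norm{R_m\mu}_2^2\le\int\Phi\,d\mu\le CK^3\exp(-m^3/4)+\eta\exp(Cm^{32})\le\exp(-m^2).
$$
But $R_{m_j}\mu=S_{\delta(m_{j+1})}\mu-S_{\delta(m_j)}\mu$. Hence the functions $S_{\delta(m_j)}\mu$, which converge weakly to $\mu$, converge in $L^2$. The norm of the limit is at most $C\delta(m_{j_0})^{-d-1}+1$, which does not depend on $\mu$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Two things remain to be done: to produce escaping walks, and to pass from absolute continuity to uniqueness.

Given $f$ and $g$, let $\Gamma(f,g)$ be the directed graph whose vertices are the $f$-orbits, and which has one edge for each $x\in M$, going from the orbit of $x$ to the orbit of $g(x)$. Loops and multiple edges are allowed. Condition~(iii) below is the analogue of the absence of tangles in a random graph~\cite{bordenave}.

\begin{lemma}\label{graph}
Let $f,g$ be conservative maps, let $H$ be a cascade issued from an admissible scale, and let $G=H\circ g$. Almost surely:
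\begin{itemize}
\item[(i)] each equation $G(x)=f^e(x)$, for $e\in\{-1,0,1\}$, has finitely many solutions;
\item[(ii)] if $\Fix f$ is finite, then it is disjoint from $G(\Fix f)$;
\item[(iii)] every connected component of $\Gamma(f,G)$ has at most one unoriented cycle.
\end{itemize}
\end{lemma}

\begin{proof}
Each $G(x)$ has density at most $K_0$, which gives (ii). It also shows that the expected number of points $x$ of a $\gamma$-net with $\dist(G(x),f^e(x))\le2\Lambda\gamma$ stays bounded as $\gamma\to0$. By Fatou's Lemma this number almost surely does not tend to infinity, and (i) follows.

If (iii) fails, some component stays connected after the removal of two distinct edges $x$ and $x'$. There are then words $\alpha,\beta,\beta'$ in $f^{\pm1},G^{\pm1}$ such that $x'=\alpha(x)$,
\begin{equation}\label{cycles}
G(x)=\beta(x),\qquad G(\alpha(x))=\beta'(x),
\end{equation}
and the evaluation of these three words at $x$ uses neither of the two edges. (Applying $G$ at $z$, or $G^{-1}$ at $G(z)$, uses the edge $z$.) For some rational $\sigma>0$, the points $x$ and $\alpha(x)$ are at distance at least $\sigma$ from each other and from all edges used. It suffices to show that this has probability zero for fixed $\alpha,\beta,\beta',\sigma$.

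Take $j$ large in terms of these data, fix all noises but $h_j$, and write $G=u\circ h_j\circ v$. Let $\gamma\le a_j$. A solution of~\eqref{cycles} gives a point $\bar x$ of a $\gamma$-net at which both equations hold up to $O(\gamma)$. Moreover, the separation holds at $\bar x$, with $\sigma/2$ in place of $\sigma$, when the words are computed with $u\circ v$ in place of $G$. This last condition does not involve $h_j$.

Fix a point $\bar x$ that satisfies it, and let $\bar x'$ be $\alpha(\bar x)$ computed with $u\circ v$. Let $I$ and $I'$ index the supports that meet the balls of radius $\sigma/(8\Lambda)$ around $v(\bar x)$ and $v(\bar x')$. Since $j$ is large, $I$ and $I'$ are disjoint, and the computation of $\alpha(\bar x)$, $\beta(\bar x)$, $\beta'(\bar x)$ with $G$ involves no variable in $I\cup I'$. Given the other variables, $G(\bar x)$ and $G(\alpha(\bar x))$ depend on $I$ and $I'$ respectively. They are thus independent, with densities at most $K_j$. The two approximate equations therefore hold with probability $O(\gamma^{2d})$. The net has $O(\gamma^{-d})$ points, and we let $\gamma\to0$.
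\end{proof}

For a walk $(g,f,p)$, let $\theta(z)$ be the sum of the $p_e(z)$ over those $e$ with $f^e(z)=z$. This function is upper semicontinuous, and is the same for the reverse walk.

\begin{lemma}\label{exact}
Let $W=(g,f,p)$ be a walk with $p_0\ge1/3$. Assume that every component of $\Gamma(f,g)$ has at most one cycle, and that $Z=\{\theta=1\}$ is disjoint from $g(Z)$. Then there is $c<1$ such that, for both $W$ and $W^*$, and for all $x,y,m$,
\begin{gather*}
P_x(x_m=y)\le2c^{\lfloor m/2\rfloor},\\
P_x\bigl(x_l=x_{2m}\text{ for some $l$ with }0<\abs{l-2m}<m\bigr)\le2mc^m.
\end{gather*}
\end{lemma}

\begin{proof}
The hypotheses are invariant under reversal, so we only treat $W$. The chain goes from $x_l$ to $g(x_l)$ with probability $\theta(g(x_l))$, and to any other given point with probability at most $2/3$. By semicontinuity, $\sup_z\theta(z)\theta(g(z))<1$. Hence any two prescribed consecutive steps have probability at most some $c<1$.

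A trajectory $x_0,\ldots,x_m$ is a sequence of edges forming a directed path in $\Gamma(f,g)$, and such a path never backtracks. In a graph with at most one cycle, two vertices are joined by at most two nonbacktracking paths of a given length, one for each way around the cycle. This proves the first inequality. If the event in the second one occurs, then the component of $x$ has a cycle with fewer than $m$ edges, and $x_{2m}$ is one of them. We conclude by the first inequality at time $2m$.
\end{proof}

Let now $f$ be as in Theorem~\ref{main}, and let $\Ucal\subseteq\Dcal$ be open and nonempty. By Proposition~\ref{gdelta}, it suffices to find one $g'\in\Ucal$ for which $(g',f\circ g')$ is uniquely stationary. By Lemma~\ref{graph}, there is $g\in\Ucal$ having the properties (i)--(iii) stated there for $G$.

The group generated by $f$ and $g$ has no finite orbit. Indeed, by (iii) such an orbit would have no more edges than vertices. It would then lie in $\Fix f$, against (ii).

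For $x\in M$ put $Y_x=\Fix f\cup\{x,f^{-1}(x)\}$. Let $\Sigma$ consist of $\Fix f$ and of the points $x$ such that $Y_x$ meets $g(Y_x)$. By (i) and (ii), $\Sigma$ is finite, so each of its points is moved out of $\Sigma$ by some word in $f^{\pm1},g^{\pm1}$. Remove from $M$ small open balls around the points of $\Sigma$. Since $d\ge2$, we obtain a compact connected set $X$ such that
\begin{equation}\label{holes}
\text{the closure of each removed ball is sent into the interior of $X$ by some word.}
\end{equation}
Cover $X$ by the open cores of finitely many local translations $T^1,\ldots,T^q$ centered in $X$. We take them so small that the support of $T^i$ lies in the interior of a closed ball $D_i$ with the following properties: $f(D_i)\cap D_i=\emptyset$, and the set
$$
Z_i=\Fix f\cup D_i\cup f^{-1}(D_i)
$$
is disjoint from $g(Z_i)$. For small $s=(s_1,\ldots,s_q)$, set
$$
\varphi_s=T^1_{s_1}\circ\cdots\circ T^q_{s_q},\qquad f_s=\varphi_s\circ f\circ\varphi_s^{-1}.
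$$

We introduce $q+1$ walks $(g,f_s,p^i)$. The first one has $p^0=(0,1/2,1/2)$, and is the one we are interested in. For $i\ge1$, let $c_i(z)=\min\bigl(1,\dist(z,D_i\cup f^{-1}(D_i))\bigr)$, and put
$$
p^i_1=\frac{c_i}3,\qquad p^i_{-1}=\frac{c_i\circ f_s^{-1}}3,\qquad p^i_0=1-p^i_1-p^i_{-1}.
$$
If $c_i(z)>0$, then neither $z$ nor $f(z)$ is in $D_i$. For small $s$, the computation of $f_s(z)$ then never enters the support of $T^i$. The walk exchanges $z$ and $f_s(z)$ only for such $z$, and so \emph{its transition probabilities do not depend on $s_i$}.

At $s=0$, Lemma~\ref{exact} applies to all these walks, because $\{\theta=1\}$ is contained in $\Fix f$ or in $Z_i$. Choose $\Lambda$ valid for all of them and all small $s$. Then choose $m_0$ so large that the bounds of Lemma~\ref{exact} are strictly below $m_0^{-200}/2$ and $1/4-2/m_0$. The probabilities in (E1) and (E2) are finite sums of nonnegative continuous weights times indicators of closed sets. They are therefore upper semicontinuous in $(x,y,s,r)$. By compactness, if $r_0$ and $\varepsilon$ are small and all $\abs{s_i}\le\varepsilon$, then the $q+1$ walks and their reverses escape with margin at scale $(m_0,r_0)$.

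Let $H$ be a new cascade, issued from $(m_0,r_0)$, and let $G=H\circ g$. Taking $m_0$ large and then $r_0,\varepsilon$ small, we also ensure that the scale is admissible, that $(q+1)r_0<1$, that $\varphi_s^{-1}\circ G\circ\varphi_s$ always belongs to $\Ucal$, and that~\eqref{holes} persists for $f_s,G$. Draw the $s_i$ uniformly in the ball of radius $\varepsilon$, independently of each other and of $H$. Let $B_i$ be the event that the stationary measures of $(G,f_s,p^i)$ have densities forming a bounded subset of $L^2$. By Theorem~\ref{ac}, $B_0\cap\cdots\cap B_q$ has positive probability.

The next step adapts the local modification argument that Newman and Schulman~\cite{ns} used to merge finitely many percolation clusters. Invariance of sets is understood modulo $\lambda$-null sets.

\begin{lemma}\label{merge}
Let $1\le i\le q$. Almost surely on $B_i$, the indicator of every Borel set invariant under $f_s$ and $G$ is almost everywhere constant on the core of $T^i$.
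\end{lemma}

\begin{proof}
Fix $H$ and the $s_j$ with $j\ne i$. This determines the Markov operator $A$ of $(G,f_s,p^i)$, and hence whether $B_i$ holds; assume that it does. The sets $E$ with $A1_E=1_E$ almost everywhere form a $\sigma$-algebra. If such a set has positive measure, then $1_E/\lambda(E)$ is a stationary density of norm $\lambda(E)^{-1/2}$. So $\lambda(E)$ is bounded below, and the $\sigma$-algebra is finite modulo null sets. Whatever $s_i$ is, it contains all sets invariant under $f_s$ and $G$. By Fubini's Theorem, it is enough to prove the following: if a fixed set $E$ is $f_s$-invariant for all $s_i$ in a set $S$ of positive measure, then $1_E$ is almost everywhere constant on the core.

For $s_i\in S$, the set $E_s=\varphi_s^{-1}(E)$ is $f$-invariant. Its part outside $D_i$ does not depend on $s_i$. Since $f(D_i)$ lies outside $D_i$, neither does $E_s\cap D_i=f^{-1}(E_s\cap f(D_i))$. Write $\varphi_s=\alpha\circ T^i_{s_i}\circ\beta$, and let $\psi=1_E\circ\alpha$. We have shown that $\psi\circ T^i_{s_i}$ is the same function for all $s_i\in S$. In the chart, with $b$ the radius of the core, this gives
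$$
\psi(x+\sigma)=\psi(x+\sigma')\qquad(\sigma,\sigma'\in S)
$$
for almost every $x$ in the ball of radius $2b$. By the Steinhaus Theorem, $S-S$ is a neighborhood of $0$. Thus on the ball of radius $3b/2$ the function $\psi$ is invariant under all small translations, and so is almost everywhere constant. Since $\varepsilon$ is small, the image of this ball under $\alpha$ contains the core.
\end{proof}

Fix $(s,H)$ in $B_0\cap\cdots\cap B_q$ for which the conclusion of Lemma~\ref{merge} holds for all $i$. The union of the cores is connected and contains $X$. Hence a set invariant under $f_s$ and $G$ is null or conull in $X$, and by~\eqref{holes} it is null or conull in $M$. The pair $(f_s,G)$ is therefore ergodic.

Let $\mu$ be stationary for $(G,f_s\circ G)$. Since $B_0$ holds, $\mu$ has a density $\rho\in L^2$, and
$$
\rho=\tfrac12\bigl(\rho\circ G^{-1}+\rho\circ(f_s\circ G)^{-1}\bigr).
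$$
The three functions have the same norm, so by strict convexity they coincide. Thus $\rho$ is invariant under $G$ and $f_s$, and by ergodicity $\mu=\lambda$. Conjugating by $\varphi_s$, we see that $g'=\varphi_s^{-1}\circ G\circ\varphi_s\in\Ucal$ makes $(g',f\circ g')$ uniquely stationary. This proves the first statement of Theorem~\ref{main}. The second follows, since $g$ and $f\circ g$ belong to the semigroup generated by $f$ and $g$.

Finally, Lemma~\ref{graph}(i) with $e=0$ shows that the maps with finitely many fixed points are dense in $\Dcal$. By Theorem~\ref{main} and Proposition~\ref{gdelta}, the pairs $(f,g)$ for which $(g,f\circ g)$ is uniquely stationary form a dense $G_\delta$ subset of $\Dcal\times\Dcal$. The map $(f,g)\mapsto(g,f\circ g)$ is a homeomorphism of $\Dcal\times\Dcal$, and Corollary~\ref{pairs} follows.

\begin{thebibliography}{99}

\bibitem{bz} T.~B\'enard and Z.~Zhang. Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime. arXiv:2605.27008.

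\bibitem{bordenave} C.~Bordenave. A new proof of Friedman's second eigenvalue theorem and its extension to random lifts. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 53:1393--1439, 2020.

\bibitem{breiman} L.~Breiman. The strong law of large numbers for a class of Markov chains. \emph{Ann. Math. Statist.}, 31:801--803, 1960.

\bibitem{bs} A.~Broder and E.~Shamir. On the second eigenvalue of random regular graphs. In \emph{28th Annual Symposium on Foundations of Computer Science}, pages 286--294, 1987.

\bibitem{befrh1} A.~Brown, A.~Eskin, S.~Filip, and F.~Rodriguez Hertz. Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method. arXiv:2502.14042.

\bibitem{befrh2} A.~Brown, A.~Eskin, S.~Filip, and F.~Rodriguez Hertz. Absolute continuity of invariant measures for random diffeomorphisms. arXiv:2610.22654.

\bibitem{brh} A.~Brown and F.~Rodriguez Hertz. Measure rigidity for random dynamics on surfaces and related skew products. \emph{J. Amer. Math. Soc.}, 30:1055--1132, 2017.

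\bibitem{dd} J.~DeWitt and D.~Dolgopyat. Conservative coexpanding on average diffeomorphisms. arXiv:2503.06855.

\bibitem{dk} D.~Dolgopyat and R.~Krikorian. On simultaneous linearization of diffeomorphisms of the sphere. \emph{Duke Math. J.}, 136:475--505, 2007.

\bibitem{c1} Generic ergodicity of volume-preserving $C^1$ diffeomorphisms. Preprint, arXiv:2612.44215.

\bibitem{kh} V.~Kaloshin and B.~Hunt. Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms~I. \emph{Ann. of Math.}, 165:89--170, 2007.

\bibitem{kn} A.~Koropecki and M.~Nassiri. Transitivity of generic semigroups of area-preserving surface diffeomorphisms. \emph{Math. Z.}, 266:707--718, 2010. arXiv:0905.0305.

\bibitem{ns} C.~M. Newman and L.~S. Schulman. Infinite clusters in percolation models. \emph{J. Statist. Phys.}, 26:613--628, 1981.

\bibitem{ps} Y.~Peres and B.~Solomyak. Absolute continuity of Bernoulli convolutions, a simple proof. \emph{Math. Res. Lett.}, 3:231--239, 1996.

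\bibitem{tong} Y.~Tong. Common invariant measures and minimality for circle maps. arXiv:2612.26904.

\bibitem{tsujii} M.~Tsujii. Physical measures for partially hyperbolic surface endomorphisms. \emph{Acta Math.}, 194:37--132, 2005.

\bibitem{zhang} Z.~Zhang. On stable transitivity of finitely generated groups of volume preserving diffeomorphisms. arXiv:1701.05272.

\end{thebibliography}

\end{document}
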